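# Long Time Stability of Two-dimensional Plane Shocks for the Compressible Euler Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the generalised Riemann problem for the two-dimensional barotropic Euler equations near one or two uniformly stable plane shocks of arbitrary strength. For smooth perturbations of size $\varepsilon$, compactly supported away from the initial discontinuity, we prove that the solution stays piecewise smooth up to the time $\varepsilon^{-2+\delta}$, for every $\delta>0$. On this interval the perturbations of the fronts and of the density decay like $t^{-1/2}$. No symmetry or irrotationality is assumed, and the exact Rankine–Hugoniot conditions are imposed. For isothermal flow the exponent matches the upper bound $C\varepsilon^{-2}$ of Lai, Xiang and Zhou.

## 1. Introduction

This paper is about the time for which a perturbed plane shock of the compressible Euler equations keeps its structure. We show that in two dimensions this time is at least $\varepsilon^{-2+o(1)}$, where $\varepsilon$ is the size of the perturbation.

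In one dimension, small decaying perturbations of Riemann solutions made of shocks give global piecewise smooth solutions (cf. [16]). In several dimensions, Majda [18] constructed uniformly stable shock fronts locally in time; see also [3, 19], and [6] for composite waves. The long time behaviour of the linearised problem has been studied in detail (cf. [2]). Nonlinear long time results were obtained for potential flow by Godin [10] and by Ginsberg and Rodnianski [9]. In that model the jump conditions are modified so that shocks create no vorticity. For recent work on viscous plane shocks and their inviscid limits, see [5, 13].

For the isothermal Euler equations, Lai, Xiang and Zhou [15] showed that the two-shock Riemann solution is not globally stable. Under sign conditions on the data, a two-dimensional solution that stays close to it lives at most until $C\varepsilon^{-2}$. They gave no lower bound, which leaves the question: *do plane shocks of the Euler equations actually persist on this time scale?*

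The comparison with nonlinear wave equations does not settle it. A curved shock creates vorticity of size $\varepsilon$, which becomes fully nonlinear at the time $\varepsilon^{-1}$. After that, one has only double exponential bounds for its derivatives. Even without shocks, the lower bound of Sideris [20] for vorticity of this size is $\varepsilon^{-1}$ (see also [12]), while Alinhac [1] reached $\varepsilon^{-2}$ under rotational symmetry.

We answer the question affirmatively, up to an arbitrarily small loss in the exponent, for every pressure law and all uniformly stable compressive shocks. To our knowledge, no existence result beyond the time $\varepsilon^{-1}$ was available for these shocks. The proof has two parts.

* A high order energy estimate, which uses no derivative of the vorticity in the region where it becomes rough.
* A decay estimate, in which the vortical velocity enters only through its energy flux across sound cones.

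Several tools come from earlier work. Regularity of material derivatives for flows with bounded vorticity [21] is known in the incompressible case [8]. The reduction of the shock conditions to a second order condition for the pressure goes back to Blokhin (cf. [4]). We also use a Morawetz estimate in the spirit of [14], a commutator with a good sign as in the red-shift argument [7], Lighthill's equation [17], and image kernels of Cagniard–de Hoop type [11].

## 2. Generalised Riemann Problem and Main Results

Let $z=(x,y)$ and $u=(u^1,u^2)$, and let $p$ be smooth with $p'>0$. The equations are
$$\rho_t+\operatorname{div}(\rho u)=0,\qquad (\rho u)_t+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=0.\tag{2.1}$$
Let $(\bar\rho,\bar u)$ be a Riemann solution with states $(\rho_-,u_-e_1)$, $(\rho_m,0)$, $(\rho_+,u_+e_1)$, separated by the shocks $x=\sigma_\pm t$. We assume that these are compressive Lax shocks,
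$$\rho_\pm<\rho_m,\qquad 0<\pm\sigma_\pm<\sqrt{p'(\rho_m)},\qquad \pm(\sigma_\pm-u_\pm)>\sqrt{p'(\rho_\pm)},\tag{2.2}$$
and that they satisfy Majda's uniform stability condition, which reads
$$p(\rho_m)-p(\rho_\pm)<\rho_m\,p'(\rho_m).\tag{2.3}$$
Condition (2.3) is automatic for convex $p$. In particular, it holds for shocks of any strength when $p=\rho^\gamma$, $\gamma\ge1$.

The initial data are
$$(\rho,u)|_{t=0}=(\bar\rho,\bar u)|_{t=0}+\varepsilon(\rho_0,u_0),\qquad \rho_0,u_0\in C_0^\infty(\mathbf R^2\setminus\{x=0\}).\tag{2.4}$$
We look for weak solutions that are smooth up to each side of two fronts $\Gamma_\pm=\{x=\sigma_\pm t+\psi_\pm(t,y)\}$. Denote by $\Omega$ the region between the fronts, and by $\partial$ the space-time gradient. Let $T(\varepsilon)$ be the maximal time for which such a solution exists with its three states and $\partial\psi_\pm$ within a fixed small distance of their unperturbed values.

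**Theorem 2.1.** *Assume (2.2)–(2.4) and let $0<\delta<1$. For all sufficiently small $\varepsilon>0$,*
$$T(\varepsilon)>\varepsilon^{-2+\delta}.$$
*Moreover, for $0<t\le\varepsilon^{-2+\delta}$,*
$$\sum_{j\le3}|\partial^j\psi_\pm|\le\frac{\varepsilon^{1-\delta}}{\sqrt{1+t}},$$
*and in $\Omega$,*
$$|\rho-\rho_m|+|\nabla\rho|+|\operatorname{div}u|\le\frac{\varepsilon^{1-\delta}}{\sqrt{1+t}},\qquad |u|+|\operatorname{curl}u|\le\varepsilon^{1-\delta}.$$

**Theorem 2.2.** *The same conclusions hold for a single shock between $(\rho_m,0)$ and $(\rho_+,u_+e_1)$ satisfying (2.2) and (2.3), with $\Omega=\{x<\sigma_+t+\psi_+\}$.*

**Theorem 2.3.** *In either case, let $p=\rho$ and assume*
$$\int_{\mathbf R^2}\big(\rho_0\cosh y+\bar\rho|_{t=0}\,(u_0\cdot e_2)\sinh y\big)\,dz>0.\tag{2.5}$$
*Then $\log T(\varepsilon)/\log(1/\varepsilon)\to2$ as $\varepsilon\to0$.*

**Remark 2.1.** The upper bound in Theorem 2.3 is obtained by the argument of [15]. The lower bound is the new part. We do not obtain the endpoint bound $T(\varepsilon)\ge c\,\varepsilon^{-2}$.

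**Remark 2.2.** The support condition in (2.4) ensures the compatibility conditions. It thus excludes the vortex sheet allowed in [15], whose local existence is a separate problem. The perturbation does reach the shocks and bend them.

Theorem 2.1 is proved in Sections 3–5, and Theorems 2.2 and 2.3 in Section 6.

## 3. Proof of Theorem 2.1: The Fronts and the Velocity

We first rewrite the jump conditions. We then state the bootstrap assumptions and derive their consequences for the velocity.

By scaling, $\rho_m=1$ and $p'(1)=1$. Write $P=(t,z)$, $\langle z\rangle=(1+|z|^2)^{1/2}$ and $\Gamma=\Gamma_+\cup\Gamma_-$. Let $\Sigma_\pm=\{x=\sigma_\pm t\}$, and let $\mathcal W$ be the wedge between these planes. In $\Omega$ set
$$h=\int_1^\rho\frac{p'(s)}s\,ds,\quad c=\sqrt{p'(\rho)},\quad U=(h,u),\quad D=\partial_t+u\cdot\nabla,\quad\omega=\operatorname{curl}u.$$
Then
$$c^{-2}Dh+\operatorname{div}u=0,\quad Du+\nabla h=0,\quad D(\omega/\rho)=0,\quad D(c^{-2}Dh)-\Delta h=\operatorname{tr}\big((\nabla u)^2\big).\tag{3.1}$$
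If $\Box_U$ denotes the principal part of $D^2-c^2\Delta$, the last equation says that $\Box_Uh$ is quadratic in $\partial U$. We write $\Box=\partial_t^2-\Delta$.

We use the local theory of uniformly stable shocks in the following standard form ([18], [19, Section 4], [3, Chapters 12 and 15]).

* Piecewise $H^\infty$ perturbations that are compatible to all orders give a unique piecewise $H^\infty$ solution.
* It continues as long as the states and $\partial\psi_\pm$ stay near the plane ones and have bounded Lipschitz norms.
* On a fixed time interval, data of size $O(\varepsilon)$ in each $H^s$ give, for small $\varepsilon$, a solution of size $O(\varepsilon)$ in each $H^s$.

We apply this from a small positive time, at which the fronts are separated and the perturbation has not reached them. By (2.2), the shocks overtake the whole upstream perturbation in a bounded time. From then on the upstream states are constant.

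We give the boundary arguments on $\Gamma_+$; those on $\Gamma_-$ follow by reflection. Put
$$\sigma=\sigma_+,\qquad\mathsf T=\partial_t+\sigma\partial_x,\qquad\mathsf N=\partial_x+\sigma\partial_t,\qquad\lambda=\frac{p(1)-p(\rho_+)}{1-\rho_+}.$$
The jump conditions give $\sigma^2=\lambda\rho_+$, so (2.2) and (2.3) imply
$$\sigma^2<\lambda<1+\sigma^2.\tag{3.2}$$
Let $\mathcal N_k$ be the class of sums of terms $b(U)\,\partial^{j_1}U\cdots\partial^{j_m}U$ with $b$ smooth, $j_i\ge1$, $\sum j_i=k$, and either $m\ge2$ or $b(0)=0$.

**Lemma 3.1.** *There are constants $s_1,s_2$ with positive real parts such that the following holds on $\Gamma_+$ wherever the upstream state is unperturbed. Let $V_i=\mathsf N+s_i\mathsf T$. Then, for $k\ge1$,*
$$|\partial^kU|\lesssim|\partial^kh|+|\mathcal N_k|,\qquad V_1V_2\mathsf T^i\partial_y^jh\in\mathcal N_{i+j+2}.\tag{3.3}$$
*Moreover, a positive combination $\mathcal J[f]$ of energy currents of $V_1f$, $\mathsf Tf$ and $\partial_yf$, for $\Box$ or $\Box_U$ and with a constant timelike multiplier, has density comparable to $|\partial^2f|^2$. Its outward flux through $\Gamma_+$ is at least*
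$$C^{-1}|\partial^2f|^2-C|V_1V_2f|^2.\tag{3.4}$$

*Proof.* The Rankine–Hugoniot conditions are
$$u=u_+e_1+g(\rho)\frac{(1,-\psi_y)}{\sqrt{1+\psi_y^2}},\qquad\frac{\sigma+\psi_t-u_+}{\sqrt{1+\psi_y^2}}=M(\rho),$$
where $g^2=(p(\rho)-p(\rho_+))(\rho-\rho_+)/(\rho\rho_+)$ and $M=\rho g/(\rho-\rho_+)$. At $\rho=1$,
$$g'=\frac{1+\sigma^2}{2\sigma},\qquad gM'=\frac{\lambda(1-\sigma^2)}{2\sigma^2}.$$
Thus $U|_{\Gamma_+}$ and $\partial\psi$ are smooth functions of each other. The fields $\mathsf T+\psi_t\partial_x$ and $\partial_y+\psi_y\partial_x$ are tangent to $\Gamma_+$. Hence an identity on $\Gamma_+$ modulo $\mathcal N_k$ may be differentiated by $\mathsf T$ or $\partial_y$, giving an identity modulo $\mathcal N_{k+1}$.

Modulo $\mathcal N_1$ we have
$$\mathsf Tu^1\equiv g'\mathsf Th,\qquad u^1_y\equiv g'h_y,\qquad\mathsf Tu^2\equiv-gM'h_y,\qquad u_t\equiv-\nabla h.$$
The mass equation then gives $\sigma u_y^2\equiv-\mathsf Nh-g'\mathsf Th$. The relation $u_t\equiv-\nabla h$ holds throughout $\Omega$, and $\sigma\partial_x=\mathsf T-\partial_t$. This proves the first part of (3.3).

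Compare the two expressions for $\mathsf T\partial_yu^2$, and use $(1-\sigma^2)h_{yy}\equiv(\mathsf T^2-\mathsf N^2)h$. We obtain
$$\big(\lambda\mathsf N^2+2\sigma\mathsf T\mathsf N+(1+\sigma^2-\lambda)\mathsf T^2\big)h\in\mathcal N_2.$$
All three coefficients are positive by (3.2). So this operator equals $\lambda V_1V_2$ with $\operatorname{Re}s_i>0$.

Use the multiplier $\mathsf T+b\mathsf N$ with $b>0$ small. If $V_i\varphi=0$, the $\Box$-energy flux of a complex function $\varphi$ through $\Sigma_+$ is a positive multiple of
$$\big(\operatorname{Re}s_i-\tfrac b2(1+|s_i|^2)\big)|\mathsf T\varphi|^2+\tfrac b2(1-\sigma^2)|\varphi_y|^2.$$
For general $\varphi$ the flux is therefore at least $C^{-1}|\partial\varphi|^2-C|V_i\varphi|^2$. This survives small changes of the normal and of the operator. Apply it to $\mathsf Tf$ and $\partial_yf$ with $i=1$, and add a large multiple of the inequality for $V_1f$ with $i=2$. ∎

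**Lemma 3.2.** *There is $R_0$, independent of $\varepsilon$, such that for $t<T(\varepsilon)$ the solution is unperturbed in $|z|\ge t+R_0$.*

*Proof.* Choose $R_0$ so that backward unit-speed cones from this set miss the upstream perturbation. In such a cone, with constants depending on the solution,
$$|\Box\partial h|\lesssim|U|+|\partial U|,\qquad|\partial_t\partial U|\lesssim|\partial^2h|+|U|+|\partial U|.$$
On $\Gamma$ we have $|V_1V_2h|\lesssim|U|+|\partial U|$ and $|\partial U|\lesssim|\partial h|$.

Patch the $\Box$-currents $\mathcal J[h]$ of the two fronts by a partition of unity. Add $|\partial U|^2\partial_t+C(|U|^2+|\partial h|^2)X$, where $X$ is future timelike and points out of $\Omega$ on $\Gamma$. For large $C$, the sum has nonnegative flux through $\Gamma$ and through the cone. Its divergence is bounded by a multiple of its density. Gronwall's inequality gives $U=0$, and then $\psi_\pm=0$. ∎

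Set
$$T_*=\varepsilon^{-2+\delta},\quad L=\log\frac1\varepsilon,\quad\mu=\varepsilon^{-\delta/100},\quad\alpha=\mu^{20}\varepsilon,\quad\kappa=\alpha T_*^{1/2}=\mu^{-30}.$$
A small $\eta>0$ and a large integer $k_*$ will be fixed in Section 4, independently of $\varepsilon$. Take $t_0\ge100(R_0+1)/\eta$ so large that the upstream states are constant for $t\ge t_0$. Let $t_0+10\le T\le T_*$ with $T<T(\varepsilon)$, and put $\Omega_T=\Omega\cap\{t_0\le t\le T\}$. From now on implicit constants are independent of $\varepsilon$ and $T$, and $o(1)$ refers to $\varepsilon\to0$.

Let $\mathfrak h=|h|+|DU|+|D^2U|$, with $\sum_{j\le3}|\partial^j\psi_\pm|$ added on $\Gamma_\pm$. Define
$$H(P)=\sup_{P'\in\overline{\Omega_T}}(5-|P-P'|)_+\,\mathfrak h(P'),\qquad d(P)=t-|z|,\qquad w=(t\langle d\rangle)^{-1/2}.$$
Integrals of $w$ are taken in the region $t_0-5\le t\le T_*+5$, $|z|\le t+R_0+10$, which contains the support of $H$. For $F\ge0$ let
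$$\|F\|_c=\sup_P\int_{C(P)}F\,dz',\qquad C(P)=\{P':d(P-P')=0\}.$$
The **bootstrap assumptions** are
$$H\le\alpha t^{-1/2},\qquad\|(H-\alpha w)_+^2\|_c\le\alpha^2,\qquad\int_{\Sigma_\pm}(H-\alpha w)_+^2\le\alpha^2.\tag{3.5}$$
The quantities involved are continuous in $T$, and (3.5) holds strictly at $T=t_0+10$.

We shall need one geometric inequality. For any $P=(t,z)$ and $1\le S\lesssim T_*$,
$$\int_{|\theta|=1}\int_0^S\frac{dr\,d\theta}{\langle t-r-|z-r\theta|\rangle}\lesssim L\Big(\frac S{\langle d(P)\rangle}\Big)^{1/2}.\tag{3.6}$$
Indeed, the function of $r$ in the bracket is concave and starts at $d(P)$. Its slope lies between $-2$ and $-(1-\cos\phi)$, where $\phi$ is the angle between $\theta$ and $z$. Where the modulus of the function is below $|d(P)|/2$, the slope is at most $-|d(P)|/2S$. So the inner integral is $\lesssim L\min(\phi^{-2},S/\langle d(P)\rangle)$, and (3.6) follows.

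By polar coordinates, the right side of (3.6) bounds $\int_{C(P)\cap\{|z'|\le S\}}w^2\,dz'$. Also, $\int_{\Sigma_\pm}w^2\lesssim L^2$.

**Lemma 3.3.** *We have $\|U(t)\|_{L^2}\lesssim\alpha L$. Moreover,*
$$F:=1_{\Omega_T}|U|^2+H^2\lesssim\alpha^2(w^2+L^2G),\tag{3.7}$$
*where $G\ge0$ is supported in $|P|\lesssim T_*$ and $\|G\|_c\le1$.*

*Proof.* Each particle enters $\Omega_T$ through $\Gamma\cup\{t=t_0\}$. Integrating $Du$ gives $|u|\lesssim\kappa$.

The energy $e=\frac12\rho|u|^2+\int_1^\rho h\,d\rho$ is conserved in $\Omega$, with flux $(e+p(\rho)-p(1))u$. The total flux through $\Gamma$ is
$$\lesssim\sum_\pm\int_{\Sigma_\pm}H^2\lesssim\alpha^2L^2.$$
This proves the first claim, and bounds the flux through any backward cone from above.

On a cone the flux density is at least $\frac12(|u|-|h|)^2-C|U|^3$. By (3.5) and (3.6), $\||h|^3\|_c\lesssim\alpha^3LT_*^{1/2}\lesssim\alpha^2$. Therefore
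$$\||u|^21_{|u|\ge2|h|}\|_c\lesssim\alpha^2L^2,$$
and (3.7) follows from (3.5). ∎

Identify $u$ with $u^1+iu^2$, and let $\mathsf d=\partial_x-i\partial_y$, so that $\mathsf du=\operatorname{div}u+i\omega$. Put
$$a(z)=\min(\alpha,\kappa/\langle z\rangle).$$
On the support of the solution, $\alpha t^{-1/2}\lesssim a$.

**Lemma 3.4.** *In $\Omega_T$ the following hold.*

1. $|u|\lesssim\alpha L$ *and* $|\mathsf du|\lesssim a$.
2. $|u(z)-u(z')|\lesssim a(z)\,r(L+|\log r|)$ *for $r=|z-z'|\le1$.*
3. $\|\nabla u\|_{L^q(B(z,1))}\lesssim qLa(z)$ *for $|x|\le6\eta t$, uniformly in $q\ge2$.*
4. $|\nabla u|\le e^{1/\varepsilon}$ *everywhere, and $|\partial U|\lesssim\kappa L/t$ for $|x|\ge\eta t$.*

*Proof.* On the inflow boundary $\Gamma\cup\{t=t_0\}$, the derivatives of $U$ of order at most two are $O(\alpha t^{-1/2})$, because $\Gamma$ is noncharacteristic. A particle entering at time $s$ therefore carries vorticity $O(\alpha s^{-1/2})$. Hence $|\mathsf du|\lesssim\alpha$.

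Interior elliptic estimates and Lemma 3.3 give $|u|\lesssim\alpha L$ at distance at least one from $\Gamma$. Closer to $\Gamma$, integrate $Du$. A particle with nonzero vorticity that entered at time $s$ thus has $\langle z\rangle\lesssim s+\alpha LT_*$. So $\langle z\rangle|\omega|\lesssim\kappa+\kappa^2L$, which proves (1).

Let $\varrho=\frac14\min(\langle z\rangle,\operatorname{dist}(z,\Gamma))$. On $B(z,\varrho)$, the root mean square oscillation of $u$ is $\lesssim La\varrho$. If $\varrho\gtrsim\langle z\rangle$, this follows from the $L^2$ bound. Otherwise $\varrho\ll t$. All particles in the ball then entered within time $O(\varrho)$, at mutual distance $O(\varrho)$, and we use the bounds on the inflow boundary and on $Du$.

On $B(z,\varrho/2)$, $u$ is therefore the Cauchy transform of $1_{B(z,\varrho)}\mathsf du$ plus a function with gradient $O(La)$. The standard bounds for this transform give (2) and (3). Near $\Gamma$, one obtains (2) by chaining such balls.

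Let $K=\exp(C\int a\,dt)$, with the integral taken along the past path of a particle. By (2), a second particle at distance $r\le\varepsilon^{50K}$ was always within distance $r^{1/K}$ of the first. Since $\omega/\rho$ is Lipschitz on the inflow boundary, its values on the two particles differ by $O(r^{1/K})$.

Also $\nabla Dh=-D^2u+O(|\nabla u||\nabla h|)$, so $\operatorname{div}u$ is locally bounded in $W^{1,4}\subset C^{1/2}$. The singular integral for $\nabla u$ now gives $|\nabla u|\lesssim KLa$.

In general $\log K\lesssim\alpha T_*=o(1/\varepsilon)$. If $|x|\ge\eta t$, the whole past path lies in $|x|\ge\eta t/2$, so $\log K\lesssim\kappa$. This proves (4). ∎

## 4. Proof of Theorem 2.1: Higher Order Estimates

The aim of this section is a bound in which each additional derivative costs only a small power of $\varepsilon$. We use material derivatives in the central region $|x|\lesssim\eta t$, and ordinary derivatives outside it.

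**Proposition 4.1.** *There are $C_1$, depending only on the background, and $C_0$, depending also on $\eta$, with the following property. For every $k_*$, with $N=C_0+C_1\eta k_*$ and $\varepsilon$ small,*
$$\|D^kU\|_{L^2(\Omega_T)}+\|\partial^kU\|_{L^2(\Omega_T\cap\{|x|\ge2\eta t\})}\lesssim\varepsilon^{-N-1},\qquad1\le k\le k_*.$$

Write $U_j=(h_j,u_j)=D^jU$. A *factor of index $j$* is an entry of $\nabla U_j$ or of $U_{j+1}$. A *product of weight $n$* is a smooth function of $h$ times $m\ge2$ factors whose indices satisfy $\sum(j_i+1)=n$. Since $[D,\partial_i]=-\partial_iu\cdot\nabla$, applying $D$ raises the weight by one. By (3.1) and induction, for $j\ge1$,
$$u_{j+1}+\bar{\mathsf d}h_j=E_j,\qquad c^{-2}h_{j+1}+\mathsf du_j=E_j',\tag{4.1}$$
where $E_j$ and $E_j'$ are sums of products of weight $j+1$.

Fix $k\ge2$. A product of weight $k+1$ is *principal* if it has two factors, of indices $0$ and $k-1$. Otherwise it is *regular*.

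**Lemma 4.1.** *Let $I\subset[t_0,T]$ be an interval of length between $1$ and $2$. Put*
$$b=\alpha(\min I)^{-1/2},\qquad A=1+\sum_{j=1}^k\|U_j\|_{L^2(\Omega\cap\{t\in I\})}.$$
*On $\{t\in I,\ |x|\le4\eta t\}$, a factor of index $1\le j\le k-1$ has $L^q$ norm*
$$\lesssim b^{1-2/q}A^{2/q},\qquad2\le q\le2(k-1)/j.\tag{4.2}$$
*On the same set, $\|t\Pi\|_{L^2}=o(1)A$ for regular products $\Pi$, and $\|t^{1/2}\Pi\|_{L^2}=o(1)A$ for products of weight $k$.*

*Proof.* For $U_{j+1}$, (4.2) is the Gagliardo–Nirenberg inequality along particle paths, since $|U_1|\lesssim b$ and the Jacobian of the flow is comparable to one. For $\nabla U_j$ we use induction on $j$, on strips that shrink from $|x|\le5\eta t$ to $|x|\le4\eta t$.

By Lemma 3.4, a factor of index zero has $L^q$ norm $\lesssim L\alpha T_*^{1/q}$ for each $2<q<\infty$. This is $\lesssim\mu\alpha$ when $q$ is large. Consider a product of $m\ge2$ factors that have already been estimated, with total index $i$. If $i\ge1$, Hölder's inequality gives
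$$\|\Pi\|_{L^q}\lesssim(\mu\alpha)^{m-1}b^{1-2/q}A^{2/q},\qquad2\le q<2(k-1)/i.$$
If $i=0$, it gives $\|\Pi\|_{L^q}\lesssim(L\alpha)^mT_*^{1/q}\lesssim b^{1-2/q}$.

The products in $E_j$ and $E_j'$ have total index at most $j-1$. So (4.1) and the interior $L^q$ estimate for $\mathsf d$ complete the induction.

A regular product has either two factors of positive index, or at least three factors. Its $L^2$ norm is accordingly $\lesssim bA$ or $\lesssim(\mu\alpha)^2A$. A product of weight $k$ has norm $\lesssim\mu\alpha A$. Since $\mu\kappa=o(1)$, the last claims follow. ∎

*Proof of Proposition 4.1.* Choose cutoffs depending on $\xi=x/t$ as follows.

* $\chi_1=1$ for $|\xi|\le3\eta$, and $\chi_1=0$ for $|\xi|\ge4\eta$.
* $\chi_2=0$ for $|\xi|\le2\eta$, and $\chi_2=1$ for $|\xi|\ge3\eta$.
* $\chi_3=1$ within $\eta$ of $\sigma_\pm$, and $\chi_3=0$ beyond distance $2\eta$.

Let $\beta_\pm=\operatorname{artanh}\sigma_\pm$. Choose $\beta(\xi)$ equal to $0$ for $|\xi|\le5\eta$ and to $\beta_\pm$ within $3\eta$ of $\sigma_\pm$. We require $0\le\beta'\le C$ and $|\beta-\operatorname{artanh}\xi|\le C\eta$ on $\Omega_T$, with $C$ independent of $\eta$. Put
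$$Z=\cosh\beta\,\partial_t+\sinh\beta\,\partial_x,\qquad Z_\perp=\sinh\beta\,\partial_t+\cosh\beta\,\partial_x.$$

We run the argument twice:

* in the *first pass*, $\gamma(t)=e^{-(t-t_0)/\varepsilon^2}$ and $k\le k_*+1$;
* in the *second pass*, $\gamma(t)=(t/t_0)^{-N-1}$ and $k\le k_*$.

Let $\vartheta(t)=\int_t^T\gamma$. In both passes $\vartheta\le t\gamma/N$. Every energy identity is multiplied by $\vartheta$ and integrated. This produces $\gamma$ times the energy density, nothing at $t=T$, and $O(1)$ at $t=t_0$. An inequality between integrals over $[t_0,t]$ that holds for all $t$ remains true with a nonincreasing weight. So Lemma 4.1 may be used with these weights.

Write $\|f\|^2=\int_{\Omega_T}\gamma|f|^2$. Fix $\eta<\eta_1<\eta_2<\dots<2\eta$, and let $O_k=\{|x|\ge\eta_kt\}$ and $\nu=\kappa^{1/2}$. Define
$$X_k=\|\chi_1U_k\|^2+\|\chi_2\partial Z^{k-1}h\|^2,\qquad M_k=\nu\int\frac{\vartheta\chi_1^2|U_k|^2}{\langle z\rangle},$$
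$$Y_k=\|1_{O_k}\partial^kU\|^2+\int_\Gamma\vartheta|\partial^kU|^2.$$
We prove by induction on $k$ that $\mathcal E=1+X_k+Y_k+M_k\lesssim1$. For $k=1$ this follows from the pointwise bounds, provided $N\ge5$.

Let $k\ge2$. A quantity bounded by $o(1)\mathcal E+C\mathcal E^{1/2}$ is called *negligible* and is denoted by $\mathcal R$. The constants $C_0,C_1$ never depend on $k$; other constants may.

By Lemma 3.4(4) and Moser's inequality, a product of at least two derivatives of $U$, of total order at most $k+1$, has $L^2(O_k)$ norm at time $t$
$$\lesssim\frac{\kappa L}t\sum_{j=1}^k\|\partial^jU(t)\|_{L^2(O_k)}.\tag{4.3}$$
Such terms contribute $\mathcal R$ to an energy identity. Products of total order $k$ have bounded weighted norm on $O_{k-1}$, by induction. The same is true on $\Gamma$, where all derivatives can be expressed by tangential ones. In particular, $\sum_{j=1}^k\|U_j\|^2\lesssim\mathcal E$. On $O_{k-1}\cap\{|\xi|\le5\eta\}$ we also have
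$$\partial Z^{k-1}h=(h_k,-u_k)+o(1)\,O(|\partial^kh|)+\text{terms of bounded norm}.\tag{4.4}$$

*Step 1: an elliptic estimate.* Let $\zeta(\xi)$ be a cutoff supported in $O_{k-1}$ and away from $\sigma_\pm$. Modulo lower order terms and terms containing $Z$, the operator $-\Box$ equals $\cosh^{-2}\!\beta\,\partial_x^2+\partial_y^2$. Iterating the elliptic estimate gives
$$\|\zeta\partial^kh\|\lesssim\|\zeta\partial Z^{k-1}h\|+\|\zeta\partial^{k-2}\Box h\|+1.$$
Since $\partial^{k-2}\Box h\in\mathcal N_k$, (4.4) yields
$$\|\zeta\partial^kh\|^2\lesssim X_k+1.\tag{4.5}$$
If $\zeta$ is a fixed cutoff supported where $\beta=\beta_\pm$, a single application of the elliptic estimate gives
$$\|\zeta\partial^2Z^{k-2}h\|^2\le C_0X_k+\mathcal R.\tag{4.6}$$

*Step 2: the fronts.* Integrate the divergence of $\vartheta\chi_3^2\mathcal J[f]$, using the $\Box_U$-currents and $f=Z^i\partial_y^jh$ with $i+j=k-2$. Here $Z$ is a constant multiple of $\mathsf T$. By (3.3), (3.4) and (4.3),
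$$\int_\Gamma\vartheta|\partial^2f|^2\le C_0N^{-1}\|1_{\operatorname{supp}\partial\chi_3}\,\partial^2f\|^2+\mathcal R.$$
The wave equation recovers the remaining normal derivatives of $h$. So (3.3), (4.5) and (4.6) give
$$\int_\Gamma\vartheta|\partial^kU|^2\lesssim X_k+\mathcal R,\qquad\int_\Gamma\vartheta|\partial Z^{k-1}h|^2\le C_0N^{-1}X_k+\mathcal R.\tag{4.7}$$

*Step 3: ordinary derivatives.* Apply the symmetric hyperbolic energy estimate to $\nabla^kU$ in $|x|\ge\eta't$, where $\frac12(\eta_{k-1}+\eta_k)\le\eta'\le\eta_k$. Absorb the commutators by (4.3) on the same region. Since $|u|\ll\eta$, the outward flux on $|x|=\eta't$ is at least $-C|\nabla^kh|^2$. Average in $\eta'$, noting that $d\eta'=|dx|/t$. By (4.5) and (4.7),
$$Y_k\lesssim X_k+\mathcal R.\tag{4.8}$$

*Step 4: the field $Z$.* A direct computation gives
$$[\Box,Z]=2(Z\beta)Z_\perp Z-2(Z_\perp\beta)Z_\perp^2+O(t^{-2})\partial,$$
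$$|Z\beta|\le C_1\eta/t,\qquad0\le Z_\perp\beta\le C_1/t.$$
Let $\varphi=Z^{k-1}h$. Up to terms that contribute $\mathcal R$,
$$\Box_U\varphi=2(k-1)\big((Z\beta)Z_\perp\varphi-(Z_\perp\beta)Z_\perp^2Z^{k-2}h\big).$$
Multiply by $\vartheta\chi_2^2Z\varphi$. In the second term, integrate by parts once in $Z$ and once in $Z_\perp$. Since $\beta'$ vanishes near $\Gamma$, this term becomes
$$-2(k-1)\int\vartheta(Z_\perp\beta)|Z_\perp\varphi|^2+\mathcal R\le\mathcal R.$$
The derivatives of $\chi_2$ and of the multiplier $Z$ are bounded by $C_0/t$. Use (4.4) where $\chi_2\ne1$, and (4.7) on $\Gamma$. We obtain
$$\|\chi_2\partial\varphi\|^2\le N^{-1}(C_0+C_1\eta k)X_k+\mathcal R.\tag{4.9}$$

*Step 5: the central region.* Let
$$W=\frac{\nu z(1+\log\langle z\rangle)}{\langle z\rangle},\qquad W_0=\frac\nu{2\langle z\rangle}-\frac12\operatorname{div}W.$$
Then $\nabla W\ge\nu/\langle z\rangle$ as a symmetric matrix. Also $|W|\lesssim\nu L$, $|\nabla W|+|W_0|\lesssim\nu L/\langle z\rangle$, and $|\nabla W_0|\lesssim\nu/\langle z\rangle$.

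Apply the $L^2$ estimate for $\mathsf d$ to $\chi_1\langle z\rangle^{-1/2}u_{k-1}$, and use (4.1) and Lemma 4.1. For every factor $f$ of index $k-1$, this gives
$$\nu\int\vartheta\chi_1^2\langle z\rangle^{-1}|f|^2\lesssim\mathcal E,\qquad\text{hence}\qquad\int\vartheta\chi_1^2La|f|^2=o(1)\mathcal E.\tag{4.10}$$

Consider the density
$$\mathfrak e=\tfrac12(c^{-2}h_k^2+|u_k|^2)-c^{-2}h_k(W\cdot u_k+W_0h_{k-1}).$$
By (4.1), which includes $\operatorname{curl}u_k=\operatorname{Im}E_k'$, the quantity $-D\mathfrak e$ equals a spatial divergence plus
$$\nabla W:u_k\otimes u_k+\frac\nu{2\langle z\rangle}(h_k^2-|u_k|^2)\ \ge\ \frac{\nu|U_k|^2}{2\langle z\rangle},$$
plus the following errors:

* terms $o(1)\nu\langle z\rangle^{-1}|U_k|^2$ and $O(\nu\langle z\rangle^{-1}|h_{k-1}||U_k|)$;
* the terms $W_0E_{k-1}\cdot u_k$ and $W_0h_{k-1}\operatorname{Re}E_k'$;
* entries of $E_k,E_k'$ times entries of $U_k$, with bounded Lipschitz coefficients.

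Multiply by $\vartheta\chi_1^2$ and integrate. The first two kinds of error are negligible by induction, (4.10) and Lemma 4.1. Here we note that $h_{k-1}$ times a factor of index zero has weight $k$.

In the third kind, regular products are negligible by Lemma 4.1. By (4.10), so are the principal products whose factor of index zero is $O(a)$. There remain the principal products containing $\bar{\mathsf d}u$ or its conjugate. Step 6 shows that these are negligible too. Estimating the derivatives of $\chi_1$ by (4.4), we get
$$\|\chi_1U_k\|^2+M_k\le C_0N^{-1}X_k+\mathcal R.\tag{4.11}$$

*Step 6: the strain $\bar{\mathsf d}u$.* We have no useful uniform bound for this factor, and need a cancellation. Set
$$f_0=-h_k/c,\qquad f_1=u_k,\qquad f_2=c\,\bar{\mathsf d}u_{k-1},\qquad f_{-m}=\bar f_m.$$
Count $+1$ for each $u$ and $\bar{\mathsf d}$, and $-1$ for their conjugates. Since $u\cdot\nabla=\frac12(u\mathsf d+\bar u\bar{\mathsf d})$, every term of $E_k$ has count $1$ and every term of $E_k'$ has count $0$. So, up to conjugation and regular products, the remaining integrals are
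$$\int B\,\bar{\mathsf d}u\,f_lf_m,\qquad l\in\{-2,-1\},\quad|m|\le1,\tag{4.12}$$
where $B$ is $\vartheta\chi_1^2$ times a bounded Lipschitz function.

Let $u^\flat$ be the spatial mollification of $u$ at scale $\varrho$, and let $v=u-u^\flat$. Take $\varrho=e^{-4/\varepsilon}$ in the first pass and $\varrho=\varepsilon^{100}$ in the second. By Lemma 3.4,
$$|\nabla u^\flat|\lesssim a\log(1/\varrho),\qquad|v|\lesssim\varrho^{1/2},\qquad|\mathsf dv|+|Dv|\lesssim a.$$
For the last bound, $Du=-\nabla h$, and the commutator of $D$ with the mollifier, applied to $u$, is $O(\varrho^{1/4})$.

The contribution of $u^\flat$ to (4.12) is negligible. In the first pass this follows from $\vartheta\le\varepsilon^2\gamma$, and in the second from (4.10).

Next, every product $\Pi$ of weight $k+1$ satisfies
$$\|\chi_1tv\Pi\|=o(1)\mathcal E^{1/2}.\tag{4.13}$$
Only $\Pi=\nabla u\cdot f$, with $f$ of index $k-1$, needs comment. In the first pass use $|\nabla u|\le e^{1/\varepsilon}$. In the second, (4.13) is clear where $|\nabla u|\le\varepsilon^{-5}$. By Lemma 3.4(3), the rest of $\nabla u$ has $L^q$ norm $\lesssim\exp(-\varepsilon^{-5}/C)$ for each fixed $q$. By the first pass at level $k+1$ and (4.2), the $L^{2k/(k-1)}$ norm of $f$ is $\lesssim\exp(\varepsilon^{-4})$. Hölder's inequality proves (4.13).

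By (4.1), for $-2\le m\le1$,
$$Df_m=c\,\mathsf df_{m+1},\qquad Df_{m+1}=c\,\bar{\mathsf d}f_m\tag{4.14}$$
modulo products of weight $k+1$, with two exceptions. For $m=1$, the first relation also contains $-c^2\bar{\mathsf d}E'_{k-1}$. For $m=-2$, the second contains the conjugate of this term. Apart from these errors, (4.14) gives
$$c\,\bar{\mathsf d}(f_lf_m)=D(f_{l+1}f_m+f_lf_{m+1})-c\,\mathsf d(f_{l+1}f_{m+1}).$$
In $\int B\,\bar{\mathsf d}v\,f_lf_m$, integrate by parts, insert this identity, and integrate by parts again. The only derivatives of $v$ that remain are $Dv$ and $\mathsf dv$, and (4.10) applies to them. Terms with undifferentiated $v$ are negligible by (4.13) and $|v|\lesssim\varrho^{1/2}$.

Up to conjugation, the exceptional errors give integrals $\int B'vf_n\bar{\mathsf d}E'_{k-1}$ with $|n|\le1$, where $B'$ has the same form as $B$. Move $\bar{\mathsf d}$ off $E'_{k-1}$. Replace $\bar{\mathsf d}f_n$ by $c^{-1}Df_{n+1}$, which involves no exceptional error, and integrate by parts in $D$.

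The new terms contain $\nabla v\,E'_{k-1}$, $Dv\,E'_{k-1}$, or undifferentiated $v$. The first two obey the bound for regular products, because $\nabla v$ and $Dv$ satisfy the $L^q$ bounds of a factor of index zero. The others are negligible as before, since $DE'_{k-1}$ has weight $k+1$. Thus (4.12) is negligible.

Finally, add (4.9) and (4.11), and take $N\ge2(2C_0+C_1\eta(k_*+1))$. Together with (4.8), this gives $\mathcal E\lesssim\mathcal R$, so $\mathcal E\lesssim1$. In the second pass $\gamma\gtrsim\varepsilon^{2N+2}$. Renaming $C_0$ and $C_1$ proves the proposition. ∎

Now fix $\eta$ with $C_1\eta\le\delta/600$. Then fix $k_*$ so large that
$$\mu^{5-n_0}\varepsilon^{-N-1}\le\varepsilon^{12},\qquad n_0=\lfloor k_*/3\rfloor.\tag{4.15}$$
Let $h^*(P)$ and $\psi^*(P)$ be the suprema of $|h|$ and $|\psi_\pm|$ over the points of $\overline{\Omega_T}$ within distance $5$ of $P$.

**Lemma 4.2.** *We have $|\partial^j\psi_\pm|\lesssim\varepsilon^{-N-1}$ for $j\le n_0+3$, and*
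$$|\partial h|\lesssim\mu^2h^*+L^2a^2+\varepsilon^{10},\qquad\mathfrak h\lesssim\mu^3(h^*+\psi^*+L^2a^2+\varepsilon^{10}).$$

*Proof.* For $|x|\ge3\eta t$, and on $\Gamma$, use Proposition 4.1 and Sobolev's inequality. Then interpolate at scale $1/\mu$, using (4.15).

For $|x|\le4\eta t$, (4.2) bounds $U_j$ by $\varepsilon^{-N-1}$ in the local space-time $W^{1,4}$ norm, for $1\le j\le n_0+1$. The same bound therefore holds in $L^\infty$. Interpolating along particle paths at scale $1/\mu$ gives
$$|D^jh|\lesssim\mu^j\sup|h|+\varepsilon^{10},\qquad j=1,2,$$
with a local supremum. The last equation of (3.1), regarded as a Poisson equation, and Lemma 3.4(3) now give the bound for $\nabla h=-Du$ in $|x|\le3\eta t+1$. One more interpolation along paths bounds $D^2u$. ∎

## 5. Proof of Theorem 2.1: Decay Estimates

We now represent the density and the fronts by explicit kernels acting on the quantity $F$ of (3.7). Let
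$$\mathfrak k(P)=\langle P\rangle^{-1/2}\langle d(P)\rangle^{-3/2}.$$
This function is *slowly varying*: its values at points a bounded distance apart are comparable. A fixed Lorentz map preserving time orientation changes it only by bounded factors.

**Lemma 5.1.** *If $|z|\lesssim t$ and $1\lesssim t\lesssim T_*$, then*
$$\int_{t'\lesssim t}\mathfrak k(P-P')w^2(P')\,dP'\lesssim Lt^{1/2}w(P).\tag{5.1}$$
*For $G$ as in (3.7), the function $g=\mathfrak k*G$ satisfies*
$$g\lesssim1,\qquad\int_{\mathcal S\cap\{|P|\lesssim T_*\}}g^2\lesssim LT_*,\tag{5.2}$$
*where $\mathcal S$ is any backward cone, or a fixed plane $x=st$ with $|s|<1$.*

*Proof.* Foliate by the cones $d(P-P')=s$. On each cone, treat $t'\le t/2$ by (3.6), with polar coordinates about the origin. For $t'\ge t/2$, use polar coordinates about $z$ and split $\langle z-z'\rangle\approx S$ dyadically. By (3.6), each piece contributes $\lesssim L(S/t)\langle d(P)-s\rangle^{-1/2}$. The left side of (5.1) is therefore
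$$\lesssim L\int\langle s\rangle^{-3/2}\langle d(P)-s\rangle^{-1/2}ds\lesssim L\langle d(P)\rangle^{-1/2}.$$

The same foliation gives $g\lesssim1$. By Cauchy–Schwarz it also gives
$$g^2(P)\lesssim\int\langle P-P'\rangle^{-1}\langle d(P-P')\rangle^{-3/2}G(P')\,dP'.$$
The integral of this kernel over the given part of a plane is $O(L)$, and $\int G\lesssim T_*$. This proves (5.2) for planes.

For a cone $C(P_1)$, we may integrate over the shell $|d(P_1-P)|\le1$ instead. Write $P=P'+(r+s,r\theta)$ and $d_1=d(P_1-P')$. The function $r\mapsto d(P_1-P)$ is concave and nonincreasing, and starts at $d_1-s$. It therefore lies in $[-1,1]$ on a set of $r\lesssim T_*$ of measure $\lesssim T_*/\langle d_1-s\rangle$. So the kernel integrates to $O(T_*/\langle d_1\rangle)$. Finally, $\int G/\langle d_1\rangle\lesssim L$. ∎

**Lemma 5.2.** *There is a slowly varying function $g$ satisfying (5.2) such that, with $\mathfrak m=\varepsilon w+\alpha^2L^2g$,*
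$$|h|\lesssim\mu^{15}\mathfrak m\ \text{ in }\Omega_T,\qquad|\psi_\pm|\lesssim\mu^{15}\mathfrak m\ \text{ on }\Gamma_\pm,\qquad L^2a^2\le\mathfrak m.$$

*Proof.* For $t\le t_0+10$ the bounds follow from the local theory. We include in $g$ the term $(a/\alpha)^2$, which satisfies (5.2).

*Step 1: Lighthill's equation.* Across the shocks, (2.1) gives
$$\Box\rho=\nabla^2:\big(\rho u\otimes u+(p(\rho)-p(1)-\rho+1)I\big).$$
The tensor is $O(|U|^2)$ in $\Omega$ and constant on each side of it. Contracting its right-hand value with $\nabla^2$ gives
$$\mathcal A_+=(1-\rho_+)\big((1-\sigma^2)\partial_x^2+(1-\lambda)\partial_y^2\big).$$
The left-hand value gives $\mathcal A_-$ in the same way.

The signed indicator function of the layer between $\Sigma_\pm$ and $\Gamma_\pm$ equals $\psi_\pm\delta(x-\sigma_\pm t)-\partial_xn_\pm$. Here $n_\pm$ is supported in the layer and $0\le n_\pm\le|\psi_\pm|$. Let $\chi(t)$ increase from $0$ to $1$ on $[t_0,t_0+1]$. Then $\tilde\rho=\chi(\rho-\bar\rho)$ satisfies
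$$\Box\tilde\rho=f+\mathcal A_+s_++\mathcal A_-s_-,\qquad s_\pm=\mp\chi\psi_\pm\delta(x-\sigma_\pm t),\tag{5.3}$$
where $f=\partial F_1+\partial^2F_2+\partial^3F_3$ with the following properties.

* $F_1$ has support in a fixed bounded set, and $\|F_1\|_{L^1}\lesssim\varepsilon$.
* $|F_2|\lesssim1_{\Omega_T}|U|^2$.
* $|F_3|\lesssim n_++n_-$.

Let $Q=t^2-|z|^2$, $K=(2\pi)^{-1}Q^{-1/2}1_{t>|z|}$ and $\Phi_\pm=K*s_\pm$. For $t\le T$,
$$\tilde\rho=K*f+\mathcal A_+\Phi_++\mathcal A_-\Phi_-.\tag{5.4}$$

*Step 2: the image kernels.* We express $\Phi_+$ in terms of $f$; the case of $\Phi_-$ is symmetric. Associate to $\mathcal A_+$ the even function
$$\mathcal A_+(\zeta)=(1-\rho_+)\big((1-\sigma^2)\sinh^2\zeta+1-\lambda\big),$$
and similarly for $\mathcal A_-$. By (3.2), $\mathcal A_\pm(\zeta)$ has no zeros in $\operatorname{Re}\zeta\ge|\beta_\pm|$.

Let $m(\zeta)=e^{-2\zeta}\tilde m(e^{-2\zeta})$, with $\tilde m$ holomorphic near the closed disc of radius $e^{-2\beta_+}$. On the half-space $x>\sigma t$ we define a function $\Theta_m$, equal to zero for $t\le|z|$. For $t>|z|$, write
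$$(t,x,y)=\tau(\cosh\zeta_0,\sinh\zeta_0,\cos\phi),\qquad0<\phi<\pi,\qquad\zeta^\pm=\zeta_0\pm i\phi,$$
and put
$$\Theta_m=\frac1{4\pi i}\int_{\zeta^-}^{\zeta^+}m(\zeta)(t\cosh\zeta-x\sinh\zeta-y)\,d\zeta.$$
Substituting $e^{-\zeta}$ as the variable and straightening the contour, we find
$$\Theta_m=\frac{Q^{3/2}}{8\pi(t+x)^2}\int_{-1}^1(1-s^2)\,\tilde m\Big(\frac{(y-is\sqrt Q)^2}{(t+x)^2}\Big)ds.\tag{5.5}$$
Thus $\Theta_m$ is $Q_+^{3/2}$ times a smooth function that is homogeneous of degree $-2$.

The integrand in the definition of $\Theta_m$ vanishes at $\zeta^\pm$. Differentiating twice therefore gives
$$\Box\Theta_m=0,\qquad\mathcal A_\pm\Theta_m=\frac{(\mathcal A_\pm m)(\zeta^+)+(\mathcal A_\pm m)(\zeta^-)}{4\pi\sqrt Q}.\tag{5.6}$$
By (5.5), these identities also hold in the sense of distributions across the cone.

Let $\mathsf R_\pm$ be the Lorentz reflection in $\Sigma_\pm$. It acts on the rapidity $\operatorname{artanh}(x/t)$ by $\zeta\mapsto2\beta_\pm-\zeta$. Let $(j)$ stand for the sign $-$ when $j$ is odd, and $+$ when $j$ is even. Starting from $B_0=I$, $r_0=0$ and $m_0=1/\mathcal A_+$, define
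$$B_j=\mathsf R_{(j)}B_{j-1},\qquad r_j=r_{j-1}+2|\beta_{(j)}|,\qquad m_j(\zeta)=-m_{j-1}(\zeta)\frac{\mathcal A_{(j)}(\zeta+r_{j-1})}{\mathcal A_{(j)}(\zeta+r_j)}.$$
Then $B_j$ acts on the rapidity by $\zeta\mapsto(-1)^j(\zeta+r_j)$, and $\|B_j\|\approx e^{r_j}$. The last quotient equals $e^{-2(r_j-r_{j-1})}(1+O(e^{-2r_{j-1}}))$. Hence $|\tilde m_j|\lesssim e^{-2r_j}$ on a fixed neighbourhood of the disc. Set
$$\mathcal G(P,P')=\sum_{j\ge0}\Theta_{m_j}(\mathsf R_+P-B_j^{-1}P').$$
Applying $\mathcal A_\pm$ in the variable $P'$ to the $j$-th term gives (5.6) with $\mathcal A_\pm(\zeta+r_j)$ in place of $\mathcal A_\pm(\zeta)$. On $\Sigma_{(j)}$ we have $B_j^{-1}P'=B_{j-1}^{-1}P'$, so the terms $j-1$ and $j$ of $\mathcal A_{(j)}\mathcal G$ cancel there. Hence
$$\mathcal A_+\mathcal G=K(P-P')\ \text{ for }P'\in\Sigma_+,\qquad\mathcal A_-\mathcal G=0\ \text{ for }P'\in\Sigma_-.\tag{5.7}$$

Let $\ell=\mu^{-3}\gg\alpha$. Fix $P_0=(t,z)$ in $\overline{\Omega_T}$ or on $\Sigma_\pm$, with $t_0+2\le t\le T$ and $|z|\le t+R_0+1$. Choose a test function $\varphi$ with the following properties.

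* It is supported in $\mathcal W$, within $C\ell$ of $P_0$, at distance at least $\ell$ from $\Sigma_\pm$, and at times before $t-\ell$.
* $|\partial^j\varphi|\lesssim\ell^{-3-j}$.
* Integration against $\varphi$ evaluates polynomials of degree less than $n_0$ at $P_0$.

For $\tilde\varphi=\mathcal A_+\varphi$ or $\tilde\varphi=\mathsf N\varphi$, let $\Xi(P')=\int\tilde\varphi(P)\mathcal G(P,P')\,dP$. When $P'$ is within $2\alpha$ of $\mathcal W$ and $t'\ge t_0$, all arguments of the $\Theta_{m_j}$ lie in $x>\sigma t$, and only finitely many terms are nonzero. There $\Xi$ is smooth and $\Box\Xi=0$.

Moreover, $\Xi$ vanishes there for $t'\ge t-\ell/2$. Indeed, folding the region $t>|x|$ onto $\mathcal W$ by successive reflections maps causal curves to causal curves. So $\mathcal G(P,P')\neq0$ forces $P'$ to lie in the past of $P$, up to a displacement $O(\alpha)$.

We may therefore pair (5.3) with $\Xi$. By (5.7),
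$$\langle\Phi_+,\tilde\varphi\rangle=-\langle f,\Xi\rangle.\tag{5.8}$$

*Step 3: estimate of the images.* Put $R=e^{r_j}$, $v=\mathsf R_+P_0-B_j^{-1}P'$ and $P_j=B_j\mathsf R_+P_0$ for $j\ge1$; for $j=0$, read $\mathsf R_+P_0$ in place of $P_j$. By (5.5), the $j$-th term $\Xi_j$ of $\Xi$ vanishes for $d(v)<-1$ and satisfies
$$|\partial^n\Xi_j(P')|\lesssim\ell^{-5}R^{n-2}\langle v\rangle^{-1/2}\langle d(v)\rangle^{1/2-n},\qquad n=1,2,3.\tag{5.9}$$
To see this, put all derivatives on $\Theta_{m_j}$ when $d(v)\ge1$, and on $\varphi$ otherwise. The kernel of $\langle K*f,\varphi\rangle$ obeys the same bound, with $R=1$ and $v=P_0-P'$.

For the finitely many terms with $R$ below a large constant, $F_2$ and $F_3$ contribute
$$\lesssim\ell^{-5}\int_{t'\le t}\mathfrak k(P_j-P')F(P')\,dP'.$$
Here we used that the mass of $n_\pm$ on a unit cube is bounded by the integral of $H^2$ over it. By (3.7) and Lemma 5.1, this is $\lesssim\ell^{-5}\alpha^2L^2(t^{1/2}w+g)(P_0)$, once we include in $g$ these finitely many Lorentz images of $\mathfrak k*G$.

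For large $R$, the point $B_j^{-1}P'$ has rapidity $-r_j+O(1)$. The support condition then gives $|P'|\lesssim t/R$ and $|v|\approx t$. In particular, there are $O(L)$ such terms. The invariance of $Q$ gives
$$|d(v)|\approx R\,|d(P_j-P')|,\qquad|d(P_0)|\approx R\,|d(P_j)|.$$
For $n=3$, (5.9) has an extra factor $R$. To remove it, integrate $n_\pm$ over a unit cube first along the direction $(1,\sigma_\pm,0)$. Along it, $d(P_j-P')$ decreases at rate at least $1-|\sigma_\pm|$, and $R\langle Rs\rangle^{-3/2}$ has bounded integral. The integration across the layer then gives $\sup\psi_\pm^2$.

So by (3.6) and (3.7), $F_2$ and $F_3$ contribute
$$\lesssim\ell^{-5}t^{-1/2}\int_{|P'|\lesssim t/R}\frac{F(P')\,dP'}{\langle d(P_j-P')\rangle^{3/2}}\lesssim\ell^{-5}\alpha^2L^2t^{-1/2}\Big(1+\frac t{R\langle d(P_j)\rangle}\Big)^{1/2}.$$
This is $\lesssim\ell^{-5}\alpha^2L^2t^{1/2}w(P_0)$.

On the support of $F_1$ we have $\langle v\rangle\approx t$ and $\langle d(P_0)\rangle\lesssim R\langle d(v)\rangle$. So $F_1$ contributes $\lesssim\ell^{-5}R^{-1/2}\varepsilon w(P_0)$, which is summable in $j$.

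Since $\alpha^2L^3T_*^{1/2}\le\varepsilon$, (5.4) and (5.8) now yield
$$|\langle\tilde\rho,\varphi\rangle|+|\langle\mathsf N\Phi_+,\varphi\rangle|\lesssim\mu^{15}\mathfrak m(P_0).\tag{5.10}$$

*Step 4: removal of the test function.* By (5.10) and Lemma 4.2,
$$|h(P_0)|\lesssim\mu^{15}\mathfrak m(P_0)+\ell\mu^2\sup_{|P-P_0|\le6}|h(P)|.$$
The function $\mathfrak m$ is slowly varying, and $\ell\mu^2=o(1)$. Dividing by $\mathfrak m$ and taking the supremum proves the bound for $h$.

The single layer $\Phi_+$ is smooth in $\mathcal W$ up to $\Sigma_+$, and is even under $\mathsf R_+$. By the jump relation, the trace of $\mathsf N\Phi_+$ on $\Sigma_+$ is a fixed nonzero multiple of $\chi\psi_+$.

The derivatives of $\Phi_+$ up to order $n_0+1$ are $O(T_*\varepsilon^{-N-1})$. For tangential derivatives this follows from Lemma 4.2. For the others, use the wave equation and interpolate in the normal direction. By Taylor's formula and (4.15), for $P_0\in\Sigma_+$,
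$$\langle\mathsf N\Phi_+,\varphi\rangle=\mathsf N\Phi_+(P_0)+O(\varepsilon^{10}).$$
The bound for $\psi_+$ now follows from (5.10). ∎

*Proof of Theorem 2.1.* Lemmas 4.2 and 5.2 give
$$H\lesssim\mu^{18}(\varepsilon w+\alpha^2L^2g).$$
Recall that $\alpha=\mu^{20}\varepsilon$ and $\kappa=\mu^{-30}$. Hence
$$H\lesssim(\mu^{-2}+\mu^{-12}L^2)\,\alpha t^{-1/2},\qquad(H-\alpha w)_+\lesssim\mu^{18}\alpha^2L^2g.$$
By (5.2), both integral quantities in (3.5) are
$$\lesssim\mu^{36}\alpha^4L^5T_*=\mu^{-24}L^5\alpha^2.$$
So for small $\varepsilon$, all bounds in (3.5) hold with an additional factor $\frac12$.

By Lemma 3.4, the solution remains close to the plane one, and its Lipschitz norm is bounded independently of $T$. The continuation criterion and continuity in $T$ give $T(\varepsilon)>T_*$, with (3.5) valid at $T=T_*$. Since $\alpha=\varepsilon^{1-\delta/5}$, the stated estimates follow from (3.5), Lemma 3.4(1) and the local theory. ∎

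## 6. Proof of Theorems 2.2 and 2.3

*Proof of Theorem 2.2.* In Sections 3–5, omit everything that refers to $\Gamma_-$. Replace $|x|$ by $x$ in the definitions of the central and outer regions, so that $\chi_1=1$ and $\chi_2=\beta=0$ for $x\le0$. The wedge $\mathcal W$ becomes a half-space, and $\mathcal G$ consists of the term $j=0$ alone. All estimates are unchanged. ∎

*Proof of Theorem 2.3.* By Theorems 2.1 and 2.2, it suffices to show that $T(\varepsilon)\lesssim\varepsilon^{-2}$. We follow [15], with the support property supplied by Lemma 3.2.

Let $v=u\cdot e_2$ and $X(t)=\int(\rho-\bar\rho)\cosh y\,dz$. The weak form of (2.1) with $p=\rho$ gives
$$X'=\int\rho v\sinh y\,dz,\qquad X''-X=\int\rho v^2\cosh y\,dz.$$
The density is bounded, and $\int_{|z|\le t+R_0}\cosh y\,dz\lesssim e^t(1+t)^{1/2}$. By Cauchy–Schwarz,
$$X''-X\gtrsim e^{-t}(1+t)^{-1/2}(X')^2.$$

Both $J=e^{-t}(X+X')$ and $e^t(X'-X)$ are nondecreasing. By (2.5), $J\ge J(0)\gtrsim\varepsilon$, while $X'-X\ge-C\varepsilon e^{-t}$. Hence $X'\ge e^tJ/4$ after a time independent of $\varepsilon$. From then on,
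$$J'\gtrsim(1+t)^{-1/2}J^2,$$
and integration gives $T(\varepsilon)\lesssim\varepsilon^{-2}$. ∎
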